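# Almost Quadratically Many Periodic Trajectories of Three-Dimensional Convex Billiards

Claude

*Autonomous unpublished manuscript*

**Abstract.** The known lower bounds on the number of $r$-periodic trajectories of a convex billiard, due to Farber, Tabachnikov, Karasev, and Blagojević–Harrison–Tabachnikov–Ziegler, are linear in $r$. We prove that a smooth strictly convex table in three-space has at least $r^{2-\varepsilon}$ connected families of trajectories of least period $r$, for every $\varepsilon>0$ and all large $r$, unless its boundary is a Zoll surface. The period need not be prime, and the trajectories need not be nondegenerate. The theorem holds for reversible Finsler billiards, and in this class the exponent 2 is optimal. Reversibility cannot be dropped: there are irreversible Finsler billiards, arbitrarily close to the round one, with at most $r$ families of each period $r$. Thus the contrast between reversible metrics and Katok's examples, familiar for closed geodesics on the two-sphere, also occurs for billiards.

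*Key words:* mathematical billiards; Finsler manifolds; periodic trajectories; closed geodesics; Poincaré–Birkhoff theorem

## 1 Introduction

Birkhoff [Bi] found two periodic trajectories of every rational rotation number in a convex planar table. For a fixed period $r$, the number of available rotation numbers is linear in $r$. In three-space, integrable examples have two rotation numbers, and so about $r^2$ families of $r$-periodic trajectories. A general table has no evident rotation numbers, and the known lower bounds have stayed at the planar rate.

### 1.1 Billiards in Euclidean geometry

Let $M\subset\mathbb R^3$ be a closed $C^\infty$ surface of positive curvature. Denote by $N_E(M,r)$ the number of $r$-periodic billiard trajectories inside $M$, up to cyclic permutation and reversal.

**Problem 1.1.** *How fast must $N_E(M,r)$ grow with $r$?*

The study of this problem began with Babenko [Bab]. In three-space the following estimates are known.

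* *Farber & Tabachnikov* [FT]. For generic $M$ and odd $r$, one has $N_E(M,r)\ge 2(r-1)$.
* *Farber* [Fa]. For every $M$ and every odd prime $r$, one has $N_E(M,r)\ge (r+1)/2$.
* *Karasev* [Kar]. For every $M$ and every odd prime $r$, one has $N_E(M,r)\ge r+1$.

All three come from the cohomology of the space of inscribed $r$-gons, which grows only linearly. Generic tables have positive topological entropy [BDLGT], but this gives no information about a prescribed table.

### 1.2 Billiards in Finsler geometry

We use the setting of Blagojević, Harrison, Tabachnikov and Ziegler [BHTZ]. The table is a domain in a smooth three-dimensional Finsler manifold with quadratically convex indicatrices. Each ordered pair of its points is joined by a unique geodesic, and its boundary $M\cong S^2$ is quadratically convex. The $r$-periodic trajectories are the critical points of the perimeter, a smooth function on the space of inscribed $r$-gons. Let $N_F(M,r)$ be their number modulo $\mathbb Z_r$.

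For odd primes $r$, the paper [BHTZ] gives $N_F(M,r)\ge r$, and $N_F(M,r)\ge 2(r-1)$ generically. Its authors suggest that reversible and irreversible billiards should behave differently; see also [ACT]. Their model is the two-sphere, where a Riemannian metric has infinitely many closed geodesics [Ban, Fr], while Katok's irreversible metrics have two [Kat]. They ask whether Finsler billiards admit examples like Katok's.

### 1.3 Statement of main results

A *family* is a connected component of the space of $r$-periodic trajectories modulo $\mathbb Z_r$. Let $C_F(M,r)\le N_F(M,r)$ be the number of families. A trajectory is *prime* if it is not a multiple of a shorter one. A metric on $M$ is *Zoll* if all its geodesics are closed and have the same least length.

**Main Theorem 1.2.**

**(A)** *Suppose that the metric induced on $M$ is reversible and not Zoll. Then, for every $\varepsilon>0$ and all sufficiently large $r$, there are at least $r^{2-\varepsilon}$ families of prime $r$-periodic trajectories. In particular,*
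$$N_F(M,r)\ge C_F(M,r)\ge r^{2-\varepsilon}.$$

**(B)** *The unit ball carries Riemannian metrics, arbitrarily close to the Euclidean one, that satisfy the assumptions of* (A) *and have $C_F(M,r)\le r^2$ for all $r\ge2$.*

**(C)** *The unit ball carries irreversible Finsler metrics, arbitrarily close to the Euclidean one, whose boundary is not Zoll and for which $C_F(M,r)=2\lfloor r/2\rfloor$ for all $r\ge2$.*

**Corollary 1.3.** *Let $M\subset\mathbb R^3$ be a smooth closed surface of positive curvature that is centrally symmetric or is not Zoll. Then $N_E(M,r)\ge r^{2-\varepsilon}$ for every $\varepsilon>0$ and all sufficiently large $r$.*

**Remark 1.4.** Some exception in (A) is necessary, since the round ball has only $\lfloor r/2\rfloor$ families. We do not treat the other Zoll surfaces or tables of higher dimension, and we do not know whether $\varepsilon$ can be removed. Part (C) concerns families: for odd $r$ they are circles, so $N_F$ itself is infinite.

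The closest earlier results concern closed geodesics. Albach [Al] proved that their growth exponent on a reversible Finsler two-sphere is at least 2, following Hingston [Hi], Angenent [An], and Hryniewicz, Momin and Salomão [HMS]. Our trajectories follow long approximate geodesics of $M$, but (A) does not follow from these theorems. A closed geodesic can be destroyed by a perturbation exponentially small in its length, and billiards are not approximated by flows that accurately.

We therefore look for a twist that survives such errors. Section 3 shows that $M$ carries either a nondegenerate simple closed geodesic of index one, or a degenerate extremal set of closed geodesics. In the first case we use the two orientations of the geodesic as a link, as in [An, HMS]. The second case resembles Hingston's, with non-isolated geodesics allowed; there we construct an approximate first integral. In both cases two integer winding numbers distinguish the families.

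## 2 From billiards to Hamiltonian flows

We write $\lambda$ for the Liouville form and $X_H$ for the vector field $\dot q=H_p$, $\dot p=-H_q$. The letters $c,C$ denote positive constants independent of $r$.

### 2.1 The billiard map near the boundary

Let $F^*$ be the dual norm of the induced metric on $M$, and let $S^*M=\{F^*=1\}$. By the reflection law, the incoming and outgoing unit covectors have the same restriction to the tangent plane of $M$. Thus the billiard map is a symplectic map $T$ of $\{F^*<1\}\subset T^*M$.

The next statement is the interpolating Hamiltonian of Marvizi–Melrose [MM] and Kovachev–Popov [KP]. We recall its proof to cover the Finsler case.

**Proposition 2.1.** *Near $S^*M$ there are a smooth function $\zeta$, a positive multiple of $1-F^*$, and a smooth function $R_t$, one-periodic in $t$ and vanishing to infinite order on $S^*M$, such that for small $\zeta>0$ the map $T$ is the time-one map of*
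$$H_t=-\tfrac23\zeta^{3/2}+R_t .$$
*The corresponding chords have length comparable to $\sqrt\zeta$.*

*Proof.* In the ambient cotangent bundle, consider the hypersurface of covectors based on $M$ and the hypersurface of unit covectors. The two quadratic convexity assumptions say that these hypersurfaces are glancing over $S^*M$. By Melrose's theorem [Me], in local Darboux coordinates they are $\{x_1=0\}$ and $\{\xi_1^2=x_1+\xi_2\}$.

In these coordinates $T$ shifts $x_2$ by $\pm2\sqrt{\xi_2}$ and fixes the other coordinates of $T^*M$. Hence $T$ is locally the time-one map of $-\frac23\zeta^{3/2}$, where $\zeta$ is a constant multiple of $\xi_2$. The sign is fixed by the direction of motion. The assertion on chords follows as well.

The leading term $-\sqrt\zeta\,X_\zeta$ of the displacement determines $d\zeta$ along $S^*M$. Replacing $\zeta$ by $\zeta+b\zeta^j$, $j\ge2$, changes the map by $-(j+\frac12)b\,\zeta^{j-1/2}X_\zeta+O(\zeta^j)$. So the local functions $\zeta$ have the same Taylor series along $S^*M$, and we patch them by a partition of unity.

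Let $\phi^t$ be the flow of $-\frac23\zeta^{3/2}$. The symplectic map $\phi^{-1}T$ agrees with the identity to infinite order on $S^*M$. In a Weinstein chart it is given by a flat closed one-form on a collar, hence by the differential of a flat function. Scaling this function gives an isotopy from the identity to $\phi^{-1}T$ with flat Hamiltonian. Make it stationary near $t=0,1$ and compose it with $\phi^t$. ∎

On $S^*M$ the field $-X_\zeta$ is a positive multiple of the geodesic field. In particular, $\lambda(-X_\zeta)>0$ nearby.

Fix $0<\varepsilon<1$ and put
$$\sigma=r^{-\varepsilon/2}.$$
A quantity is *negligible* if it is $O(r^{-N})$ for every $N$. For functions, this is required of a fixed, sufficiently large number of derivatives. In the region $\zeta\le C\sigma$ the term $R_t$ is negligible. Consequently $\zeta$ changes there by a negligible amount in time $r$.

### 2.2 A Poincaré–Birkhoff theorem

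We need a variant, with an action bound, of the theorems of Conley–Zehnder [CZ] and Fonda–Ureña [FU].

Let $D\subset\mathbb R^2$ be a convex quadrilateral. Label each side *entrance* or *exit*, opposite sides alike, and let $D^-$ be the union of the exit sides. Then $H_*(D,D^-)\ne0$. A vector at $J\in\partial D$ is *admissible* if it points strictly inward across each entrance side through $J$, and strictly outward across each exit side through $J$.

Let $G_t(\theta,J)$, $0\le t\le t_1$, be a $C^3$ Hamiltonian on an open subset of $(\mathbb R/\mathbb Z)^2\times\mathbb R^2$. Assume that all solutions starting over $D$ exist up to time $t_1$. Fix $m\in\mathbb Z^2$. For a solution, with $\theta$ lifted to $\mathbb R^2$, put
$$w=\theta(t_1)-\theta(0)-m,\qquad 
\mathcal A=\int_0^{t_1}\big(\langle J,\dot\theta\rangle-G_t\big)\,dt-\langle J(0),w\rangle .$$

**Proposition 2.2.** *Let $A\in\mathbb R$, and let $D'$ be $D$ or one of its sides. Suppose that:*

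1. *$\mathcal A<A$ for all solutions starting over $D'$, and the map $H_*(D',D'\cap D^-)\to H_*(D,D^-)$ is nonzero;*
2. *at each $J\in\partial D$ there is an admissible vector $v$ such that $\langle w,v\rangle>0$ for all solutions with $J(0)=J$ and $\mathcal A\le A$.*

*Then some solution starting over $D$ is closed and has $w=0$ and $\mathcal A\le A$.*

*Proof.* We use broken trajectories, as in [Ch]. Cut off $G_t$ away from the solutions starting over $D$, and divide $[0,t_1]$ into $n$ short intervals. The flow over the $i$-th interval has a compactly supported generating function $W_i(\theta_i,J_{i-1})$:
$$\theta_i-\theta_{i-1}=\partial_JW_i,\qquad J_i-J_{i-1}=-\partial_\theta W_i .$$
Set $\theta_0=\theta_n-m$ and
$$\mathcal F=\sum_{i=1}^n\big(\langle J_{i-1},\theta_i-\theta_{i-1}\rangle-W_i(\theta_i,J_{i-1})\big).$$
Take $(\theta_n,J_0)$ as base variables. As fibre variables $\xi$ take the differences $\theta_{i+1}-\theta_i$ and $J_i-J_0$, $1\le i<n$. After a linear change of $\xi$,
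$$\mathcal F=\langle m,J_0\rangle+|\xi^+|^2-|\xi^-|^2+(\text{a function with bounded gradient}).$$
Points with $\nabla_\xi\mathcal F=0$ correspond to solutions with $J(0)=J_0$ and $\theta(t_1)=\theta_n$. At such points
$$\mathcal F=\mathcal A,\qquad \partial_{J_0}\mathcal F=-w,\qquad \partial_{\theta_n}\mathcal F=J(t_1)-J(0).$$

Let $\mathcal B=(\mathbb R/\mathbb Z)^2\times D\times\{|\xi^\pm|\le\varrho\}$, with $\varrho$ large. Let $\mathcal B^-$ be the union of its faces $J_0\in D^-$ and $|\xi^-|=\varrho$. Suppose that $\mathcal F$ has no critical point in $\mathcal B\cap\{\mathcal F\le A\}$.

Then there is a vector field $V$ pointing strictly outward across the faces in $\mathcal B^-$ and strictly inward across the other faces, with $d\mathcal F(V)<0$ on $\{\mathcal F\le A\}$. These conditions are open and convex, so it suffices to satisfy them at each point. Where $\mathcal F>A$ this is immediate. Where $\nabla_\xi\mathcal F\ne0$, take a large multiple of $-\nabla_\xi\mathcal F$, adding an admissible vector if $J_0\in\partial D$. At the remaining points take the vector $v$ of assumption 2 if $J_0\in\partial D$, and $-\nabla\mathcal F$ otherwise.

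Let $\mathcal B'$ be the part of $\mathcal B$ over $D'$. The flow of $-\nabla_\xi\mathcal F$, stopped at $|\xi^-|=\varrho$, deforms $\mathcal B'$ into $\{\mathcal F\le A\}\cup\mathcal B^-$. The flow of $V$, stopped at $\mathcal B^-$, then deforms it into $\mathcal B^-$. Thus the inclusion $(\mathcal B',\mathcal B'\cap\mathcal B^-)\to(\mathcal B,\mathcal B^-)$ is zero in homology. By the Künneth formula, this contradicts assumption 1. ∎

## 3 Closed geodesics on the boundary

Throughout Sections 3 and 4 the metric on $M$ is reversible and not Zoll.

For a simple closed geodesic, let $\mu_0<\mu_1\le\cdots$ be the periodic eigenvalues of its Jacobi operator. We use the following facts of Sturm–Liouville theory [Ea]. The first eigenfunction is positive. When the spectral parameter lies in $(\mu_0,\mu_1)$, the monodromy has trace less than 2, and solutions turn clockwise in the position–momentum plane with rotation number $\rho\in(0,1)$. Near the ends of this interval the monodromy is elliptic, and $\rho$ tends to 0 and to 1, respectively.

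**Proposition 3.1.** *At least one of the following holds.*

**(I)** *There is a simple closed geodesic with $\mu_0<0<\mu_1$.*

**(II)** *There are a compact connected union $\widehat K\subset S^*M$ of closed orbits of equal length, and a smooth map $\Theta$ from a neighborhood of $\widehat K$ to $\mathbb R/\mathbb Z$, with the following properties.*

* *$\Theta$ has positive derivative along the geodesic flow and degree one on each orbit in $\widehat K$.*
* *A neighborhood of $K=\widehat K\cap\Theta^{-1}(0)$ in $\Theta^{-1}(0)$ embeds in the $(u,\eta)$-plane, with $d\lambda=d\eta\wedge du$.*
* *Near $K$ the first return map $f$ is given by*
$$f(z)-z=X_S\Big(\frac{z+f(z)}2\Big).\tag{3.1}$$
*Here $S$ is smooth and does not change sign, $K$ is a component of $\{S=0\}$, and $\det\operatorname{Hess}S=0$ on $K$.*

For the rest of this section we assume that (I) fails.

### 3.1 An extremal set of geodesics

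Let $L$ be the length function on the space of smooth oriented embedded circles, with the $C^1$ topology. Curves near a simple closed geodesic are graphs of periodic functions. For such a curve $\beta$, let $\delta(\beta)$ be the supremum norm of its Euler–Lagrange expression.

**Lemma 3.2.** *For some $\ell$, the set of simple closed geodesics of length $\ell$ has a component $\mathcal K_0$ satisfying one of the following conditions:*

* (a) *$\mu_1=0$ on $\mathcal K_0$, and $L(\beta)\ge\ell-C\delta(\beta)^2$ near each member of $\mathcal K_0$;*
* (b) *$\mu_0=0$ on $\mathcal K_0$, and $L(\beta)\le\ell+C\delta(\beta)^2$ near each member of $\mathcal K_0$.*

*Proof.* Take a tiny oriented circle. Let $\ell$ be the infimum of $\max L$ over the paths of embedded circles joining it to its reverse. Every such path contains a curve bisecting the area of $M$, so $\ell$ exceeds the length of the tiny circle. Let $\mathcal K$ be the compact set of simple closed geodesics of length $\ell$.

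We use curve shortening for reversible Finsler metrics [DMMS, Theorem 1.2]. For every neighborhood $\mathcal N$ of $\mathcal K$, it deforms each path whose maximal length is sufficiently close to $\ell$ into $\{L<\ell\}\cup\mathcal N$, without increasing lengths.

Let $\mathcal V$ be the component of $\{L<\ell\}$ containing the tiny circle, and let $\mathcal W$ be the union of the other components. The reverse circle lies in $\mathcal W$. As in [PS], some component $\mathcal K_0$ of $\mathcal K$ meets both $\overline{\mathcal V}$ and $\overline{\mathcal W}$. Indeed, otherwise $\mathcal K$ splits into two disjoint compact sets, one missing $\overline{\mathcal W}$ and the other missing $\overline{\mathcal V}$. For small $\mathcal N$, no path in $\{L<\ell\}\cup\mathcal N$ could then join $\mathcal V$ to $\mathcal W$. Therefore
$$\text{every neighborhood of $\mathcal K_0$ meets at least two components of }\{L<\ell\}.\tag{3.2}$$

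The sign of $\mu_0$ is constant on $\mathcal K_0$. For if $\mathcal K_0$ is not a point, all its members are degenerate, and the disjoint closed sets $\{\mu_0=0\}$ and $\{\mu_1\le0\}$ cover it. The case $\mu_0>0$ gives a local minimum of $L$ and contradicts (3.2).

*Suppose that $\mu_0<0$.* Let $\gamma\in\mathcal K_0$ have first eigenfunction $e$. There is $t_0>0$ such that, for all $C^1$-small $u$, the function $t\mapsto L(u+te)$ is uniformly concave on $[-t_0,t_0]$ and is less than $\ell$ at both ends. Hence every nearby curve with $L<\ell$ is joined in $\{L<\ell\}$ to one of the two push-offs $\pm t_0e$.

The components containing these push-offs are locally constant in $\gamma$, so they are constant on $\mathcal K_0$. By (3.2) they are different. Consequently
$$\max_{|t|\le t_0}L(u+te)\ge\ell\quad\text{for all small }u .$$
Taking for $u$ a small multiple of the second eigenfunction excludes $\mu_1<0$. Since (I) fails, $\mu_1=0$. By uniform concavity the maximum above is at most $L(u)+C\delta(u)^2$. This proves (a).

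*Suppose that $\mu_0=0$.* Each $\gamma\in\mathcal K_0$ has a positive periodic Jacobi field, and its second variation is positive definite on variations vanishing at one point. So for each nearby point $y$ of a transversal arc, $L$ is uniformly convex on the nearby loops through $y$. Its minimum is attained on a geodesic loop $\gamma_y$, possibly with a corner at $y$. These loops foliate a neighborhood of $\gamma$ and include all nearby closed geodesics.

Thus the continuum $\mathcal K_0$ locally embeds in an interval, and is a point, an arc or a circle. It is not a circle, since a torus does not cover the sphere. We may therefore use one immersed transversal for a whole neighborhood of $\mathcal K_0$. Put $l(y)=L(\gamma_y)$.

By convexity, every nearby curve with $L<\ell$ is joined in $\{L<\ell\}$ to a smoothing of some $\gamma_y$ with $l(y)<\ell$. By (3.2), the set $\{l<\ell\}$ is not an interval. Hence there are $y_1<y_2$, as close as we wish to the parameter set of $\mathcal K_0$, such that the maximum of $l$ on $[y_1,y_2]$ is attained only in the interior.

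Replace $\ell$ by this maximum, and $\mathcal K_0$ by a component of the set where it is attained. Its members are simple closed geodesics, because $l'=0$ there. They have $\mu_1>0$ by continuity, and $\mu_0\le0$ because $l''\le0$. Since (I) fails, $\mu_0=0$. For a nearby curve $\beta$ through $y$, uniform convexity gives $L(\beta)\le l(y)+C\delta(\beta)^2$. This proves (b). ∎

### 3.2 Proof of Proposition 3.1

*The section.* Let $\widehat K\subset S^*M$ be the union of the lifts of the members of $\mathcal K_0$. The geodesic flow makes it a principal circle bundle over $\mathcal K_0$. Since the metric is not Zoll, $\widehat K$ is a proper compact subset of $S^*M\cong\mathbb RP^3$, so $\check H^3(\widehat K;\mathbb Z)=0$. The base $\mathcal K_0$ locally embeds in the plane. The Gysin sequence
$$\check H^3(\widehat K)\to\check H^2(\mathcal K_0)\to\check H^4(\mathcal K_0)=0$$
shows that $\check H^2(\mathcal K_0)=0$, so the bundle is trivial.

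Approximate an equivariant map $\widehat K\to\mathbb R/\mathbb Z$ by a smooth map on a neighborhood, and average it along the flow over time $\ell$. This gives $\Theta$. The set $K\cong\mathcal K_0$ is connected.

A small neighborhood of $K$ in $\Theta^{-1}(0)$ has genus zero. Otherwise it contains two loops crossing once. Flow the first loop until it returns to the section, and close the resulting cylinder by a short homotopy in the section. Flow the second loop to $\Theta=1/2$. We get a two-cycle and a loop with intersection number $\pm1$, contradicting $H_2(\mathbb RP^3;\mathbb Z)=0$. By Moser's theorem, a neighborhood of $K$ therefore embeds in the plane preserving area.

*The function $S$.* Along $K$ the map $f$ is the identity and $Df$ is unipotent. Hence $z\mapsto\bar z=(z+f(z))/2$ is a diffeomorphism near $K$. Define
$$S(\bar z)=\ell-\oint\lambda ,\tag{3.3}$$
where the loop consists of the orbit from $z$ to $f(z)$ and the straight segment back. Write $f(z)-z=(\Delta u,\Delta\eta)$. The first variation formula gives $dS=\Delta u\,d\bar\eta-\Delta\eta\,d\bar u$, which is (3.1).

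Put $\delta=|f(z)-z|=|\nabla S(\bar z)|$. Interpolating between the two ends of the geodesic arc gives a smooth closed curve $\beta$ with $\delta(\beta)=O(\delta)$. The lift of $\beta$ and the loop in (3.3) cobound a triangle of size $O(\delta)$ and a strip of width $O(\delta)$. The long direction of the strip is within $O(\delta)$ of $\ker d\lambda$. Hence
$$L(\beta)=\ell-S(\bar z)+O(\delta^2).$$

Consider case (b) of Lemma 3.2. Near every point of $K$ we obtain
$$S\ge-C|\nabla S|^2 .\tag{3.4}$$
At a point of $K$, formula (3.1) gives $\det(v,Df\,v)=-\operatorname{Hess}S(\bar v,\bar v)$, where $\bar v=(v+Df\,v)/2$. Since $\mu_0=0$, the matrix $Df$ is a limit of $SL_2(\mathbb R)$-conjugates of small clockwise rotations. So $\operatorname{Hess}S\ge0$ on $K$. Its determinant vanishes because $Df$ has eigenvalue 1.

These facts imply $S\ge0$ near $K$. Take a point of $K$ as the origin. Given $\alpha>0$, for small $\varrho$ we have $S\ge-\alpha\varrho^2$ on the disc of radius $2\varrho$. Suppose that $S(z)<0$ and $|z|<\varrho$. Follow $-\nabla S$ from $z$ at unit speed for time $\varrho$. By (3.4), $\sqrt{-S}$ grows at rate at least $1/(2\sqrt C)$, so we reach a point with $S\le-\varrho^2/(4C)$. For small $\alpha$ this is a contradiction.

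In case (a), $Df$ is a limit of conjugates of small counterclockwise rotations, and the same argument applies to $-S$.

In either case the zeros of $S$ near $K$ are critical points, so they represent simple closed geodesics of length $\ell$. Thus $K$ is a component of $\{S=0\}$. ∎

## 4 Periodic trajectories near the boundary

**Theorem 4.1.** *In case* (I)*, for large $r$ there are at least $c\,r^2\sigma/\log r$ families of prime $r$-periodic trajectories.*

**Theorem 4.2.** *In case* (II)*, for large $r$ there are at least $c\,r^2\sigma^{1.01}/\log r$ such families.*

In both proofs $B$ is a large constant, and $a$ is a prime satisfying
$$r\sqrt\sigma\le a\le2r\sqrt\sigma,\qquad a\nmid r .\tag{4.1}$$
There are at least $c\,r\sqrt\sigma/\log r$ such primes. The number $a$ will be a winding number of an $r$-periodic solution. Since it is coprime to $r$, the trajectory will be prime.

### 4.1 Invariant surfaces along a geodesic of index one

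Let $\gamma$ be as in (I). By reversibility, the unit covectors of its two orientations are opposite. Identify $M$ with the round unit sphere so that $\gamma$ is the equator and these covectors annihilate the meridians.

Let $x\in\mathbb R/\mathbb Z$ be the longitude, $u$ the latitude, $\eta$ the momentum conjugate to $u$, and $z=(u,\eta)$. The symplectic surface $Z=\{z=0\}\subset T^*M\setminus0$ has two components $Z_\pm$. They meet $S^*M$ in the two lifts $\gamma_\pm$ of $\gamma$. Near these lifts we use the coordinates $(x,s,z)$, where $s=\zeta$.

We will twice use the following *straightening*. Suppose that the graphs $z=\nu g(x,s)$, $0\le\nu\le1$, are symplectic. Then the two components of $z-\nu g$ have nonzero Poisson bracket along the graph. Hence there is a unique $\alpha_\nu(x,s)$ for which the flow of the Hamiltonian $\langle\alpha_\nu,z-\nu g\rangle$ carries $Z$ through these graphs. The coefficient $\alpha_\nu$ vanishes where $g$ does, and it is negligible if $g$ is.

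The nondegenerate orbits $\gamma_\pm$ continue to closed orbits of $X_\zeta$ on the nearby levels. These fill graphs $z=g(x,s)$ with $g(x,0)=0$. The graphs of $\nu g$ contain $\gamma_\pm$ and are transverse to $S^*M$, so they are symplectic for small $s$. The straightening, cut off away from $\gamma_\pm$, preserves $S^*M$ and fixes $\gamma_\pm$. After conjugating by it, we may assume that $X_\zeta$ is tangent to $Z$ for $|\zeta|\le\delta_0$, with $\delta_0$ small and fixed.

Take $\pm x$ as the independent variable near $\gamma_\pm$, and call it $x$. For $s$ comparable to $\sigma$, the equations of $H_t$ become
$$\frac{dz}{dx}=A(x,s)z+O(|z|^2),\qquad \frac{ds}{dx}=0,\qquad \frac{dt}{dx}=\frac{k(x,s,z)}{\sqrt s},\tag{4.2}$$
up to negligible terms. The displayed terms do not depend on $t$, and $A$, $k$ and the quadratic remainder are smooth up to $s=0$. The monodromy $Q(s)\in SL_2(\mathbb R)$ of the linear part has trace less than 2. At $s=0$ its rotation number is the same $\rho\in(0,1)$ for both orientations.

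Choose a smooth function $h(s)$ such that

* $h=0$ for $s\le\sigma/(8B)$, and $h$ is constant for $s\ge\delta_0$;
* $h'=-\sqrt s$ on $[\sigma/(4B),\delta_0/2]$, and $-\sqrt s\le h'\le0$ for all $s\ge 0$.

Extend $h(\zeta)$ to $T^*M$ by constants on the two sides of the collar. Let $W=\{\sigma/B\le\zeta\le B\sigma\}$.

**Lemma 4.3.** *For large $r$ there is a one-periodic Hamiltonian $G_t=h(\zeta)+R'_t$ whose flow preserves $Z$, where $R'_t$ is negligible and supported in $\sigma/(3B)\le\zeta\le3B\sigma$, with the following properties.*

*Up to an additive constant and a one-periodic symplectic change of variables negligibly close to the identity, $G_t$ equals $H_t$ near $W$, except possibly in the tubes $|z|\le r^{-4}$ around $Z_\pm$. If it differs in such a tube, then every solution meeting the tube in $W$ stays in $|z|\le Cr^{-3}$ for time $r$ in both directions.*

*Proof.* First multiply $R_t$ by a cutoff in $\zeta/\sigma$, equal to 1 near $W$ and supported in $[1/(2B),2B]$. We treat each of $Z_\pm$ separately. By Taylor's formula there are two cases.

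*Case 1: $\operatorname{tr}Q(s)\ge-2-O(s^N)$ for every $N$ as $s\downarrow0$.* Cut off $R_t$ inside the tube so that it vanishes near $Z_\pm$. It remains negligible, and $Z_\pm$ is now invariant.

The eigenvalues of $Q(s)$ have modulus at most 1 plus a negligible amount. So the fundamental matrix of the linear part has norm $O(r)$ over $x$-intervals of length $O(r)$. For a solution meeting the tube, variation of constants gives
$$\sup|z|\le Cr\cdot r^{-4}+Cr^2\big(\sup|z|^2+\text{negligible}\big).$$
A continuity argument yields $|z|\le Cr^{-3}$.

*Case 2: $\operatorname{tr}Q(s)=-2-s^jb(s)$, with $j\ge0$ and $b(0)>0$.* The eigenvalues are $-e^{\pm\chi(s)}$, where $\chi(s)/s^{j/2}$ is smooth and positive. We find a nearby invariant manifold; compare [CT] for $j=0$.

Let $m$ be the least even integer with $m\ge\sigma^{-j/2}$. Rescale by
$$s=\sigma\hat s,\qquad t=r^q\hat t,\qquad z=r^{-q}\hat z,$$
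where $q$ is a large integer, $\hat t\in\mathbb R/\mathbb Z$ and $\hat s\in[1/(4B),4B]$. Express $\hat z$ in a unit eigenbasis of $Q(s)$.

The change of basis, its inverse, and the linear flow over $m$ turns are bounded by a fixed power of $r$, together with their derivatives up to order 10. In the rescaled equations, the nonlinear term and $d\hat t/dx$ are $O(r^{1-q})$. Hence, for $q$ large and fixed, the map over $m$ turns converges in $C^{10}$, as $r\to\infty$, to
$$(\hat s,\hat t,\hat z_1,\hat z_2)\mapsto\big(\hat s,\hat t,e^{\psi(\hat s)}\hat z_1,e^{-\psi(\hat s)}\hat z_2\big),\qquad\psi>0 .$$
Near the ends of its interval $\hat s$ is conserved, so we may close this interval to a circle by interpolation.

For the limit map, $\{\hat z=0\}$ is a compact invariant manifold, normally hyperbolic of every order. By the persistence theorem [HPS], for large $r$ our map has an invariant graph, bounded in $C^{10}$, which is its maximal invariant set in a fixed neighborhood.

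The manifold $\{\hat z=0\}$ is invariant up to a negligible error. By hyperbolicity, every orbit staying in that neighborhood has negligible $\hat z$. So the graph is negligible in $C^0$, and by interpolation in $C^9$.

The solutions through this graph fill a negligible graph $z=g(x,s,t)$. For a large fixed $q'$, they are exactly the solutions with $|z|\le r^{-q'}$ for all $x$. Thus $g$ is one-periodic in $x$ and $t$, and it vanishes on the levels where the perturbation was cut off. Straighten $g(\cdot,\cdot,t)$ for each $t$. The transformed Hamiltonian has the required properties. ∎

### 4.2 Proof of Theorem 4.1

*Coordinates.* A nonzero covector $\xi\notin Z$ determines an oriented great circle of the round sphere, other than the equator. Let $\varphi$ be the longitude of its ascending node. Let $\vartheta$ be the arc from that node to the base point of $\xi$. Both are measured in turns. Let $I$ and $p$ be $2\pi$ times the round norm and the vertical angular momentum of $\xi$.

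These are Delaunay's variables. They identify the complement of $Z$ with $(\mathbb R/\mathbb Z)^2\times\{|p|<I\}$, and $\lambda=I\,d\vartheta+p\,d\varphi$. The signs of $u$ and $\eta$ are those of $\sin2\pi\vartheta$ and $\cos2\pi\vartheta$. So the increment $\Delta\vartheta$ along a path counts the clockwise turns of $z$, up to a bounded error. Near $Z_\pm$ the longitude is $\varphi\pm\vartheta+O(1)$.

*Winding estimates.* The constants below do not depend on $B$, once $r$ is large. Since $X_\zeta$ and $X_{R'_t}$ are tangent to $Z$, the solutions of $G_t$ in the collar $0<\zeta\le\delta_0$ satisfy
$$|\dot\vartheta|\le C\sqrt\zeta .\tag{4.3}$$

Fix $\rho<\rho'<1$. For large $m_0$, the linear part of (4.2) at $s=0$ rotates every vector by less than $\rho'm_0$ turns over $m_0$ turns of $x$. By continuity the same holds for the solutions of $G_t$ in a fixed neighborhood of $\gamma_\pm$. Here we use that $Z$ is invariant, so the error in $dz/dx$ is a negligible multiple of $|z|$. We choose $\delta_0$ so that this neighborhood contains $Z_\pm\cap\{0\le\zeta\le\delta_0\}$.

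Thus $\Delta\vartheta\le\rho'(\Delta\vartheta\pm\Delta\varphi)+C$ for every arc of a solution in this neighborhood. With $\kappa=1/\rho'-1>0$, this reads
$$\pm\Delta\varphi\ge\kappa\,\Delta\vartheta-C .\tag{4.4}$$

*Existence.* Let $a$ satisfy (4.1), and let $b$ be an integer with $|b|\le\kappa a/2$. We apply Proposition 2.2 with $t_1=r$, $m=(a,b)$ and
$$D=\{I_0\le I\le I_1,\ |p|\le I-\delta_r\}.$$
The constants $I_0$ and $I_1$ are chosen so that the corresponding sides lie on the inner and the outer side of the collar. The number $\delta_r>0$ is so small that solutions starting over the slanted sides either are stationary or obey (4.4) for time $r$. This is possible because $Z$ is invariant.

Label the slanted sides exit and the other two entrance. Let $D'$ be the side $I=I_1$, and let $A=(1+\kappa)I_1a$.

* Over $D'$ the Hamiltonian vanishes. So $w=(-a,-b)$ and $\mathcal A=aI+bp<A$. Away from the corners take $v=(-1,0)$.
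* Over $I=I_0$ the Hamiltonian is a negative constant bounded away from zero. So $\mathcal A\ge cr-Ca>A$, and assumption 2 is vacuous on this closed side.
* At the other points of the side $\pm p=I-\delta_r$ take $v=(-\kappa,\pm1)$. This vector is admissible, also at the corner on $D'$. By (4.4), $\langle w,v\rangle\ge\kappa a/2-C>0$.

The side $D'$ joins the two exit sides, so assumption 1 holds. We obtain an $r$-periodic solution with winding numbers $(a,b)$ and $\mathcal A\le Ca$.

*The solution is a billiard trajectory.* It is not stationary, so it lies in the collar. Along it, $\zeta$ equals a constant $s$ up to a negligible error. By (4.3) and (4.1), $s\ge c\sigma$.

Since $\lambda(-X_\zeta)>0$, we have $\mathcal A\ge r|h(s)|-1$, which forces $s<\delta_0/2$. If $s\ge\sigma$, it follows that $\mathcal A\ge cr\sqrt s-1$, and hence $s\le C\sigma$. For large $B$ the solution therefore lies in $W$.

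It misses the exceptional tubes of Lemma 4.3. Otherwise it would stay near $Z$ for a whole period, and (4.4) would contradict $|b|\le\kappa a/2$. So it gives an $r$-periodic billiard trajectory.

*Different pairs give different families.* By Sard's theorem the perimeter is constant on a family. In $W$ it is comparable to $r\sqrt\zeta$. For large $B$, the entire family of our trajectory thus stays in the interior of $W$.

Within this family, consider the trajectories that miss $Z$ and the exceptional tubes and have winding numbers $(a,b)$. They form an open set. It is also closed, since by (4.4) such trajectories cannot approach $Z$ or the tubes. So the pair $(a,b)$ is constant on the family. There are at least $c\,r^2\sigma/\log r$ pairs. ∎

### 4.3 The return map near an extremal set

Assume (II). We write the estimates for $S\ge0$. If $S\le0$, they apply to $-S$, and only the direction of rotation changes.

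Extend $\Theta$ to a neighborhood of $\widehat K$ in $T^*M$, and let $\Sigma=\Theta^{-1}(0)$. Extend $z=(u,\eta)$ to be constant along the characteristics of the hypersurface $\Sigma$. Then $(z,s)$, with $s=\zeta$, are coordinates on $\Sigma$ near $K$.

Let $P$ be the first return map of the flow of $H_t$ to $\Sigma\times\mathbb R/\mathbb Z$, the last factor being time. Put $E=-H_t$. By the Poincaré–Cartan invariant, $P$ is exact symplectic for $\lambda+E\,dt$. For $s$ comparable to $\sigma$, the functions $(u,\eta,t,E)$ are Darboux coordinates.

If we omit $R_t$, then $E=\frac23s^{3/2}$ is conserved. The return map $f_s$ on each level is given by (3.1), with a function $S_s$ defined by (3.3). This function is smooth in $(z,s)$, and $S_0=S$. The first variation formula gives
$$\Delta t=\partial_ES_s=s^{-1/2}\partial_sS_s ,$$
where $\partial_sS_s>0$ is the return time of $-X_\zeta$. Thus the unperturbed return map is the four-dimensional midpoint map (3.1) of $S_s$, regarded as a function of $(z,E)$. From now on, $s$ denotes $(3E/2)^{2/3}$.

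**Lemma 4.4.** *For $s$ comparable to $\sigma$ there is a Hamiltonian isotopy in the variables $(z,t,E)$, defined for all $z\in\mathbb R^2$, whose final map equals $P$ for $z$ in a fixed neighborhood of $K$. Along every path of this isotopy $E$ changes negligibly, and the total change of $t$ is comparable to $s^{-1/2}$.*

*Proof.* The matrix $DX_S$ is nilpotent on $K$. Hence the midpoint maps of $\nu S_s$, $0\le\nu\le1$, are defined near $K$. They are generated by the Hamiltonian
$$G_\nu(z,s)=S_s(y),\qquad z=y+\tfrac\nu2X_{S_s}(y).$$
We have $\partial_sG_\nu>0$ near $K$. Choose a cutoff $\chi(z)$ supported in this neighborhood and equal to 1 near $K$. Replace $G_\nu$ by $\chi G_\nu+(1-\chi)s$. Its $s$-derivative lies between two positive constants.

Next, turn on the remainder. The return maps of $-\frac23\zeta^{3/2}+\nu R_t$ form an exact symplectic isotopy with negligible velocity, hence with a negligible Hamiltonian. Multiply this Hamiltonian by $\chi$ and concatenate the two isotopies. ∎

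We call one run of this isotopy a *step*.

### 4.4 An approximate first integral

Let $\Omega_\tau$ be the component of $\{S<\tau\}$ containing $K$. These sets shrink to $K$ as $\tau\to0$, because $K$ is a compact component of $\{S=0\}$. The next lemma holds even if $K$ is wild or $S$ is flat.

**Lemma 4.5.** *For small $\tau$ and $z\in\Omega_{10\tau}$, there is an orthonormal basis $e_1,e_2$ such that the function*
$$y\mapsto\tau^{-1}S\big(z+\tau^{1/3}y_1e_1+\tau^{1/2}y_2e_2\big)$$
*is bounded on the unit disc in each $C^k$ norm, uniformly in $z$ and $\tau$.*

*Proof.* Let $q$ be the Hessian of $S$ at $z$, and let $\mu$ be its least eigenvalue. For $|v|\le\tau^{1/3}$,
$$S(z+v)=dS(v)+\tfrac12q(v)+O(\tau).$$
Nonnegativity at $z\pm v/2$ gives
$$|dS(v)|\le\tfrac14q(v)+C\tau .\tag{4.5}$$
In particular $\mu\ge-C\tau^{1/3}$ and $S(z+v)\ge\frac14q(v)-C\tau$.

If $\mu/\tau^{1/3}$ is large, then $S>10\tau$ on the circle $|v|=\tau^{1/3}$, and so $K$ lies inside this circle. The least eigenvalue of the Hessian is Lipschitz and vanishes on $K$. Hence $\mu\le C\tau^{1/3}$ in any case.

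Take for $e_1$ an eigenvector with eigenvalue $\mu$. On the rescaled disc the quadratic term is $O(\tau)$, and by (4.5) so is the linear term. All rescaled derivatives of order at least three are $O(\tau)$ as well. ∎

Formula (3.1) is the implicit midpoint rule, and we use its modified Hamiltonian [HLW, Chapter IX]. For each $n$ there is an expression
$$\widetilde S=S+B_2(S)+\dots+B_n(S),$$
where $B_j$ is a homogeneous polynomial of degree $j$ in the derivatives of $S$, with the following property. If $S=O(\delta)$ in every $C^k$ norm on a disc, then on a smaller disc the midpoint map of $S$ and the time-one map of $\widetilde S$ differ by $O(\delta^{n+1})$. The construction commutes with affine changes of coordinates, Hamiltonians being divided by the Jacobian.

In the coordinates of Lemma 4.5, and for $s\le\tau^2$, the Hamiltonian is $\tau^{-5/6}S_s=O(\tau^{1/6})$. We obtain the following.

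**Corollary 4.6.** *For each $N$ there is a smooth function $\widetilde S_s(z)$ such that, for small $\tau$, $0\le s\le\tau^2$ and $z\in\Omega_{10\tau}$:*

1. *$\widetilde S_s(z)=S(z)+O(\tau^{7/6})$;*
2. *$f_s(z)$ is within $O(\tau^N)$ of the time-one image of $z$ under the flow of $\widetilde S_s$;*
3. *this flow line, and any step passing through $z$, stay in a convex set on which $S=S(z)+O(\tau^{7/6})$.*

Now fix
$$\tau=\sigma^{1/100},\qquad \tau_1=\tau^7,\qquad \tau_2=\tau,$$
and choose $N$ so that $r\tau^N\le\sigma$. Write $\widetilde S=\widetilde S_0$, so that $\widetilde S_s=\widetilde S+O(\sigma)$. Induction on the number of steps, forward and backward, gives the following.

**Corollary 4.7.** *If a path of at most $r$ steps meets $\Omega_{3\tau_i}$, then it stays in $\Omega_{4\tau_i}$. Along it $S$ varies by $o(\tau_i)$, and the values of $\widetilde S$ at the ends of the steps vary by $O(\sigma)$.*

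### 4.5 Two curves with different frequencies

We use Yomdin's quantitative Sard theorem [Yom]. For a $C^4$ function on a compact planar domain, the values taken where the gradient has norm at most $\beta$ form a set of measure $O(\beta^{1/2})$. Also, by the coarea formula, the integral over all levels of the periods of the closed level curves is at most the area of the domain.

Hence we can choose $c_i\in[\tau_i,2\tau_i]$ such that $|\nabla\widetilde S|\ge\tau_i^3$ on the level $c_i$, and all closed orbits on this level have period at most $C/\tau_i$. Let $V_i$ be the component of $\{\widetilde S<c_i\}$ containing $K$, and let $\Gamma_i$ be its outer boundary curve. Then
$$\Omega_{\tau_i/2}\subset V_i,\qquad\overline{V_i}\subset\Omega_{3\tau_i}.$$
In particular, $\Gamma_2$ surrounds $\Gamma_1$, and $\Gamma_1$ surrounds $K$.

Let $\omega_i$ be the inverse period of the flow of $\widetilde S$ on $\Gamma_i$. In the coordinates of Lemma 4.5 its vector field has $C^1$ norm $O(\tau_i^{1/6})$. An orbit through the center needs time at least $c\tau_i^{-1/6}$ to leave the disc. If it stays in the disc, its period is at least $2\pi$ divided by the Lipschitz constant [Yor]. So $\omega_i\le C\tau_i^{1/6}$, and
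$$\omega_1\le C\tau^{7/6},\qquad \omega_2\ge c\tau .\tag{4.6}$$

Fix a point $z_0\in K$.

**Lemma 4.8.** *There are Darboux coordinates $(\varphi,J)\in\mathbb R/\mathbb Z\times(0,\infty)$ on $\mathbb R^2\setminus\{z_0\}$ in which $\Gamma_i=\{J=J_i\}$, such that paths of $a$ steps satisfy*
$$\Delta\varphi\le Ca\tau^{7/6}\ \text{ if they start on }\Gamma_1,\qquad 
\Delta\varphi\ge c_0a\tau\ \text{ if they start on }\Gamma_2 ,$$
*where $c_0>0$ does not depend on $r$.*

*Proof.* Put $\beta=\tau_i^3$ and $Y=\nabla\widetilde S/|\nabla\widetilde S|^2$. Flowing $\Gamma_i$ along $Y$ sweeps out a band $|\widetilde S-c_i|\le\beta^3$, on which $|\nabla\widetilde S|\ge\beta/2$. On this band take action-angle coordinates, with $J$ the enclosed area and $\varphi=0$ on one trajectory of $Y$. By isotopy extension and Moser's theorem, the coordinates on the two bands extend to the punctured plane.

We have $[Y,X_{\widetilde S}]=-(\operatorname{div}Y)X_{\widetilde S}$ and $|\operatorname{div}Y|\le C\beta^{-2}$. Integrating along the level curves gives, for the frequency $\omega$ on the band,
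$$\Big|\frac{d\log\omega}{d\widetilde S}\Big|\le C\beta^{-2},\qquad|\nabla\varphi|\le C\beta^{-2}.$$
In particular, $\omega=\omega_i(1+o(1))$ on the band.

Each step ends within $O(\sigma)$ of the time-one image under the flow of $\widetilde S$. Since $\sigma=\tau^{100}$ and $\beta^3\ge\tau^{63}$, Corollary 4.7 shows that the ends of all steps remain in the band. By Corollary 4.6(3), a step and the corresponding flow line lie in a convex set missing $z_0$. So each step increases $\varphi$ by
$$\omega_i(1+o(1))+O(\sigma\beta^{-2})=\omega_i(1+o(1))+O(\tau^{58}).$$
Now apply (4.6). ∎

### 4.6 Proof of Theorem 4.2

*Existence.* Let $a$ satisfy (4.1), and let $b$ be an integer in $[c_0a\tau/4,\,c_0a\tau/2]$. If $S\le0$, use $-b$ instead. We apply Proposition 2.2 to $a$ consecutive steps, with angles $(\varphi,t)$, momenta $(J,E)$, $m=(b,r)$, and
$$D=\{J_1\le J\le J_2,\ \sigma/B\le s\le B\sigma\}.$$
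Paths starting over $D$ avoid $z_0$. Indeed, by Corollary 4.7 a path through $z_0$ stays in $\Omega_{\tau_1/2}$, strictly inside $\Gamma_1$.

By Lemma 4.8, $\Delta\varphi-b$ has opposite strict signs over the sides $J=J_1$ and $J=J_2$. By Lemma 4.4, $\Delta t$ is comparable to $a/\sqrt s$. So for large $B$, the difference $\Delta t-r$ is positive over $s=\sigma/B$ and negative over $s=B\sigma$.

On each side choose the coordinate vector $v$ normal to it for which $\langle w,v\rangle>0$, and label the side accordingly. Opposite sides receive the same label. At a corner take the sum of the two vectors. With $D'=D$ and $A$ large, Proposition 2.2 gives a closed path with $\Delta\varphi=b$ and $\Delta t=r$.

*The path gives a billiard trajectory.* Its projection to the plane meets $\overline{V_2}$. Otherwise it would stay inside $\Gamma_2$ and miss a connected set joining $z_0$ to $\Gamma_2$, so its winding number about $z_0$ would be zero.

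By Corollary 4.7 the path stays in $\Omega_{4\tau}$, where a step is the true return map $P$. Hence it gives an $r$-periodic solution of $H_t$, that is, an $r$-periodic billiard trajectory.

*Different pairs give different families.* The trajectory determines $a$ as the degree of $\Theta$ on the solution. It determines $b$ as the winding number about $z_0$ of the closed path of steps through its crossings of $\Sigma$.

For fixed $(a,b)$, the trajectories arising from closed paths that start over $D$ form a compact set. Such paths start over the interior of $D$, because $w\ne0$ over $\partial D$. Any nearby $r$-periodic trajectory crosses $\Sigma$ nearby and has the same winding numbers. So this set is also open, and it is a union of families.

The number of pairs $(a,b)$ is at least $c\,r^2\sigma\tau/\log r$. ∎

## 5 Proofs of the main results

**Part (A).** Combine Proposition 3.1 with Theorems 4.1 and 4.2. For $\sigma=r^{-\varepsilon/2}$, both lower bounds exceed $r^{2-\varepsilon}$ when $r$ is large.

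**Parts (B) and (C).** Let $p$ be the angular momentum about the vertical axis on $T^*\mathbb R^3$. For a small rational $\alpha>0$, consider the dual norms
$$\text{(B)}\quad\sqrt{|\xi|^2+\alpha p^2},\qquad\qquad\text{(C)}\quad|\xi|+\alpha p .$$
The first is Riemannian. The second is Katok's deformation [Kat] of the Euclidean metric. For small $\alpha$ the unit ball remains strictly convex.

Adding a conormal of the unit sphere does not change $p$, so the reflection law on covectors is the Euclidean one. The functions $|\xi|$ and $p$ commute. Hence $T$ is the Euclidean billiard map followed by a rotation about the vertical axis. Consider a Euclidean chord with central angle $\psi$, whose plane has inclination $i$. The angle of this rotation is
$$\text{(B)}\quad\beta=\alpha\sin\psi\cos i,\qquad\qquad\text{(C)}\quad\beta=2\alpha\sin(\psi/2).$$
There are three kinds of periodic trajectories.

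1. *Equatorial trajectories.* Measure $\psi\in(0,2\pi)$ counterclockwise and take $i=0$. The function $\psi+\beta$ increases from 0 to $2\pi$. So there are exactly $r-1$ circles of $r$-periodic points.

2. *Trajectories whose Euclidean chords are diameters.* In (B) they all have period two and form one connected set. In (C) the map on their endpoints is the antipodal map composed with the rotation through $2\alpha$. Since $\alpha/\pi$ is irrational, only the vertical diameter is periodic.

3. *All other trajectories.* Here $T^r$ acts by the rotation through $r\psi$ about the normal to the plane of the chord, followed by the rotation through $r\beta$ about the vertical axis. The two axes differ, so periodicity means that both rotations are trivial:
$$r\psi\in2\pi\mathbb Z,\qquad r\beta\in2\pi\mathbb Z .$$
In (B) there are at most $r^2/2$ such pairs $(\psi,\beta)$, and each determines one torus. In (C) the first condition makes $r\beta$ a nonzero algebraic number, so the second fails because $\pi$ is transcendental.

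Thus $C_F(M,r)\le r^2/2+r\le r^2$ in (B). In (C) there are $r-1$ families for odd $r$, and $r$ families for even $r$.

Neither boundary is Zoll. In (B) the equator is shorter than the meridian circles. In (C) the two orientations of the equator have different lengths. ∎

**Proof of Corollary 1.3.** If $M$ is not Zoll, apply (A) with $\varepsilon/2$ and use $N_E\ge N_F/2$. If $M$ is Zoll and centrally symmetric, its quotient is a projective plane all of whose geodesics are closed. This quotient has constant curvature [Pr], so $M$ is a round sphere and $N_E(M,r)$ is infinite. ∎
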